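\documentclass[a4paper, 11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\title{Liftings of smooth Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
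\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
The liftings of a smooth Fano variety from a finite field to characteristic zero are governed by its deformation ring modulo $p$-power torsion. We determine which rings arise in this way, up to adding formal variables: they are the flat arithmetic singularities whose generic fibre is smooth and has stably trivial tangent bundle. In particular, a lifting can require any prescribed ramification, while some singularities with smooth generic fibre never occur.
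\end{abstract}

\maketitle

\section{Main results}

We fix a finite field $k$ of characteristic $p$ and set $W = W(k)$ and $K = W[1/p]$.
A \textit{Fano variety} is a smooth, projective, geometrically connected variety with ample anticanonical bundle.

\subsection*{Deformation rings}

Let $\cC$ be the category of complete Noetherian local $W$-algebras with residue field $k$.
We write $A \sim A'$ if there is an isomorphism of $W$-algebras $A[[t_1, \ldots, t_a]] \cong A'[[t_1, \ldots, t_b]]$ for some $a$ and $b$.
We call $A \in \cC$ \textit{arithmetic} if it is the completed local ring of a scheme of finite type over $\bZ$ at a closed point.
The \textit{flat part} $A^{\fl}$ is the quotient of $A$ by its $p$-power torsion.
This torsion is bounded, so $A \sim A'$ implies $A^{\fl} \sim A'^{\fl}$.

For a Fano variety $X$ over $k$, let $\Def_X$ be its deformation functor on the Artinian objects of $\cC$, and let $R_X \in \cC$ be a hull \cite{Sch}.
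If $\Spf R \to \Def_X$ is smooth, then $R$ is a power series ring over $R_X$ \cite[Tag 06T5]{Stacks}.
Every lifting of $X$ to a flat $W$-algebra in $\cC$ is induced by a homomorphism from $R_X^{\fl}$, so this ring describes the liftings of $X$ to characteristic zero.

\subsection*{Stable parallelizability}

For $A \in \cC$, let $\widehat{\Omega}_A$ be the module of continuous differentials over $W$.
We say that $A$ is \textit{stably parallelizable in characteristic zero} if it has the following property:
\begin{itemize}
    \item There are integers $a, b \geq 0$ such that $\widehat{\Omega}_A[1/p] \oplus A[1/p]^{a} \cong A[1/p]^{b}$.
\end{itemize}
This property is invariant under $\sim$ and depends only on $A^{\fl}$.
For an arithmetic ring it implies that the generic fibre is smooth.

\subsection*{Main theorem}

We will see that $R_X$ is always equivalent to an arithmetic ring.
The following theorem therefore lists all the possibilities for $R_X^{\fl}$ when $X$ lifts to characteristic zero.

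\begin{thm}\label{thm:main}
    Let $A \in \cC$ be arithmetic and flat over $W$. The following are equivalent:
    \begin{enumerate}[label=\upshape{(\roman*)}]
        \item There is a Fano variety $X$ over $k$ with $R_X^{\fl} \sim A$.
        \item The ring $A$ is stably parallelizable in characteristic zero.
    \end{enumerate}
    If they hold, $X$ can be taken to be a projective bundle over a product of Grassmannians.
\end{thm}

For complete intersections we realize $A$ as $R_X$ itself (Corollary \ref{cor:ci}).
In general we do not determine which $p$-power torsion can occur in $R_X$.

In characteristic zero, Fano varieties are unobstructed by the Akizuki--Nakano vanishing theorem; smoothness of the variety is essential here, see for example \cite{PV}.
In characteristic $p$, Fano threefolds over an algebraically closed field lift to the Witt vectors by the work of Kawakami and Tanaka \cite{KT}.
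In higher dimension the vanishing theorems fail: see Totaro \cite{Tot19} for Kodaira vanishing, and Waldron and Witaszek \cite{WW} for a Fano fourfold with $\rH^1(\cO) \neq 0$.
For varieties with ample \emph{canonical} bundle, Vakil \cite{Vak} proved that every singularity of finite type over $\bZ$ occurs in a deformation space.
Theorem \ref{thm:main} is the counterpart of this result for liftings of Fano varieties.
It shows that unobstructedness in characteristic zero is not the only restriction, and that there is exactly one more.

\subsection*{Strategy of the proof}

The restriction arises because, in characteristic zero, the tangent bundle of a suitable Hilbert scheme is the whole of a perfect complex which is defined over $W$.

For the converse, we write $A$ as the flat part of a ring cut out by equations $g = 0$ which are transversal in characteristic zero.
Up to formal variables, this ring does not change if the equations are replaced by $g = p^N y$, with $y$ free and $N$ large.
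Following Mn\"ev \cite{Mne}, we may take $g$ to be bilinear.
The modified equations then say that the two maps of a monad of representations of a product of copies of $\GL_{p^N}$ compose to zero, the factor $p^N$ being the trace of the identity matrix.
Finally we approximate the classifying stack of this group by a product of large Grassmannians, as in \cite{Tot99}.
This preserves the deformation theory of the monad and makes the associated projective bundle Fano.
The use of representations to control liftings goes back to Serre \cite{Ser}, and Mn\"ev's construction was applied to vector bundles by Payne \cite{Pay}.

\section{Generically transversal rings}

The following class of rings connects the two conditions of Theorem \ref{thm:main}.

\begin{defin}\label{defin:GT}
    Let $P$ be a power series ring over $W$ in $d$ variables, and let $f = (f_1, \ldots, f_r)$ be a tuple of elements of its maximal ideal.
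    We call $f$ \textit{generically transversal} if the ideal generated by the $f_j$ and the $r \times r$ minors of the Jacobian matrix of $f$ contains a power of $p$.

    A ring $A \in \cC$ is \textit{generically transversal} if $A \cong P/(f)$, where $P$ is the completed local ring of $\bA^d_{\bZ}$ at a closed point with residue field $k$, and $f$ is a generically transversal tuple of polynomials with integer coefficients.
\end{defin}

A tuple $f$ is generically transversal if and only if the $(d-r)$-th Fitting ideal of $\widehat{\Omega}_{P/(f)}$ contains a power of $p$.
So the condition depends only on the ring $P/(f)$ and the number $d - r$.

\begin{prop}\label{prop:GT}
    Let $A \in \cC$ be arithmetic, flat over $W$, and stably parallelizable in characteristic zero.
    Then $A \cong A_0^{\fl}$ for a generically transversal ring $A_0$.
\end{prop}

\begin{proof}
    Write $A = \widehat{\cO}_{S, s}$, where $S = \Spec C$ is flat and of finite type over $\bZ$.
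    We have $\widehat{\Omega}_A = \Omega_{C/\bZ} \otimes_C A$.
    Let $a, b$ be as in the definition of stable parallelizability, and present $\Omega_{C/\bZ} \oplus C^a$ as the cokernel of a matrix $\mu$ over $C$.
    After clearing denominators, an isomorphism with $A[1/p]^b$ and its inverse give an integer $e$ and matrices $\alpha, \beta, \eta$ over $A$ with
    \[
    \alpha \mu = 0, \qquad \alpha \beta = p^e, \qquad \beta \alpha = p^e + \mu \eta .
    \]
    By Artin approximation \cite{Art}, these equations have a solution in the henselization of $\cO_{S, s}$.
    Replacing $S$ by an affine \'etale neighbourhood of $s$ with the same residue field, we may assume that the cotangent sheaf of $S_{\bQ}$ is stably free.
    In particular $S_{\bQ}$ is smooth \cite[Tag 04QN]{Stacks}.

    Write $C = \bZ[x]/I$, where $x$ is a finite set of variables.
    The conormal sequence of $S_{\bQ}$ is split exact, so $I_{\bQ}/I_{\bQ}^2$ is stably free.
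    After adding variables which map to zero in $C$, it is free.
    Choose $f_1, \ldots, f_c \in I$ which give a basis.
    The image of $I_{\bQ}$ in $\bQ[x]/(f_1, \ldots, f_c)$ equals its own square, so it is generated by an idempotent.
    Represent this idempotent by $h/q$, with $h \in I$ and $q$ a positive integer.
    Introduce a new variable $t$ and set
    \[
    f_{c+1} = (q - h) t - q, \qquad S_0 = \Spec \bZ[x, t]/(f_1, \ldots, f_{c+1}).
    \]
    Putting $t = 1$ defines a closed immersion $S \hookrightarrow S_0$.
    Over $\bQ$, the equation $f_{c+1} = 0$ inverts the complementary idempotent $1 - h/q$, so $S_{\bQ} = S_{0, \bQ}$.
    Since $S$ is flat, its ideal in $S_0$ is the ideal of $\bZ$-torsion.
    Thus $A = A_0^{\fl}$ for $A_0 = \widehat{\cO}_{S_0, s}$.

    Along $S_{\bQ}$ the differentials $df_1, \ldots, df_c$ are linearly independent and do not involve $dt$, and $\partial f_{c+1}/\partial t = q$.
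    Hence the ideal of $\bZ[x,t]$ generated by the $f_j$ and the Jacobian minors of size $c + 1$ contains a non-zero integer.
    This proves that $A_0$ is generically transversal.
\end{proof}

\begin{prop}\label{prop:necessary}
    Let $X$ be a Fano variety over $k$.
    Then $R_X$ is equivalent to an arithmetic ring and is stably parallelizable in characteristic zero.
\end{prop}

\begin{proof}
    Choose $e > 0$ such that $\omega_X^{-e}$ is very ample and has no higher cohomology, and embed $X$ in $\bP^q_k$ by the complete linear system.
    Let $Z$ be the open subscheme of the Hilbert scheme of $\bP^q_W$ which parametrizes Fano varieties.
    The relative Picard scheme of the universal family is separated, so the locus $U \subset Z$ where the classes of $\cO(1)$ and $\omega^{-e}$ agree is a closed subscheme.
    Let $u \in U(k)$ be the point given by $X$.
    Since $\rH^1(X, \omega_X^{-e}) = 0$, sections of $\omega^{-e}$ lift along infinitesimal deformations of $X$.
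    Hence $\Spf \widehat{\cO}_{U, u} \to \Def_X$ is smooth, and $R_X \sim \widehat{\cO}_{U, u}$.
    The latter ring is arithmetic, because $U$ is defined over $\bZ$ and $W$ is a completion of a ring of integers.

    Let $Y \subset \bP^q$ be a Fano variety in characteristic zero.
    The Kodaira and Akizuki--Nakano theorems give
    \[
    \rH^i(Y, \cO_Y) = \rH^i(Y, \omega_Y^{-e}) = \rH^{i+1}(Y, T_Y) = 0 \qquad (i > 0).
    \]
    In particular the relative Picard scheme is unramified over $Z_K$, so $U_K$ is open in $Z_K$.
    If $Y$ is a point of $U_K$, the Euler sequence and the normal bundle sequence show that the normal bundle of $Y$ has no higher cohomology.
    Let $\pi$ be the universal family over $U$ and $\cN$ its normal bundle.
    It follows that $U_K$ is smooth and that
    \[
    T_{U_K} \cong (R\pi_* \cN)|_{U_K}.
    \]
    The complex $R\pi_* \cN$ is perfect on all of $U$.
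    After shrinking $U$ to an affine neighbourhood of $u$, it is represented by a complex $F^0 \to \cdots \to F^c$ of finite free modules.
    We obtain an exact sequence
    \[
    0 \to T_{U_K} \to F^0[1/p] \to \cdots \to F^c[1/p] \to 0,
    \]
    which splits.
    So $T_{U_K}$ and its dual are stably free, and the claim follows by pulling back to $\widehat{\cO}_{U, u}[1/p]$.
\end{proof}

\begin{prop}\label{prop:realize}
    For every generically transversal ring $A$, there is a Fano variety $X$ over $k$ with $R_X \sim A$, which is a projective bundle over a product of Grassmannians.
\end{prop}

We postpone the construction of $X$ to Section \ref{sec:realize}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
    Proposition \ref{prop:necessary} shows that (i) implies (ii).
    Assume (ii), and let $A_0$ be as in Proposition \ref{prop:GT}.
    Proposition \ref{prop:realize} gives $X$ with $R_X \sim A_0$, and then $R_X^{\fl} \sim A_0^{\fl} \cong A$.
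\end{proof}

\section{Main technical lemma}

Our construction imposes equations only modulo a high power of $p$.
The next lemma shows that this is enough for generically transversal equations.
It is a form of the implicit function theorems of Tougeron \cite{Tou} and Elkik \cite{Elk}.

\begin{lem}\label{lem:key}
    Let $P = W[[x_1, \ldots, x_d]]$ and let $f = (f_1, \ldots, f_r)$ be a generically transversal tuple.
    For all sufficiently large $N$, there is an isomorphism of $W$-algebras
    \[
    P[[y_1, \ldots, y_r]]/(f_1 - p^N y_1, \ldots, f_r - p^N y_r) \cong (P/(f))[[z_1, \ldots, z_r]].
    \]
\end{lem}

\begin{proof}
    We regard $x, y, z$ and $f$ as column vectors, and let $Df$ be the $r \times d$ Jacobian matrix.
    For each $r \times r$ minor $\delta$ of $Df$, Cramer's rule gives a $d \times r$ matrix $B_{\delta}$ with $Df \cdot B_{\delta} = \delta \cdot \id_r$.
    Taking a linear combination, we find an integer $e \geq 0$, a matrix $B$ and a row vector $c$ over $P$ such that
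    \[
    Df \cdot B = (p^e + c f) \cdot \id_r .
    \]
    Let $N \geq 2e$.
    By Taylor's formula, there is a vector $Q$ with entries in $(z)^2 \subset P[[z]]$ such that
    \begin{align*}
    f(x + p^{N-e} B z) &= f + p^{N-e} (p^e + c f) z + p^{2N - 2e} Q \\
    &= (\id_r + p^{N-e} z c) f + p^N (z + p^{N - 2e} Q).
    \end{align*}
    Define $\sigma \colon W[[x, y]] \to W[[x, z]]$ by
    \[
    \sigma(x) = x + p^{N-e} B z, \qquad \sigma(y) = z + p^{N - 2e} Q .
    \]
    Modulo the maximal ideal, the Jacobian matrix of $\sigma$ is block triangular with identity matrices on the diagonal.
    So $\sigma$ is an isomorphism.
    It sends $f - p^N y$ to $(\id_r + p^{N-e} z c) f$, and the matrix $\id_r + p^{N-e} z c$ is invertible.
\end{proof}

\section{Proof of Proposition \ref{prop:realize}}\label{sec:realize}

We first apply Lemma \ref{lem:incidence} of the appendix to $A$.
It provides finite sets $\cP$ and $\cL$, a subset $\Gamma \subset \cP \times \cL$, vectors $\bar{u}_a \in k^3$ for $a \in \cP$, and covectors $\bar{\xi}_l$ for $l \in \cL$.
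Let $P'$ be the power series ring over $W$ carrying the universal lifts $u_a$ and $\xi_l$.
The tuple $(\xi_l(u_a))_{(a, l) \in \Gamma}$ is generically transversal and defines a ring equivalent to $A$.
By Lemma \ref{lem:key}, we can fix $n = p^N \geq 2$ such that
\begin{equation}\label{eq:tube}
    A \sim P'[[\, y_{al} : (a, l) \in \Gamma \,]] \big/ \big( \xi_l(u_a) - n y_{al} : (a, l) \in \Gamma \big).
\end{equation}

\subsection*{The base}

Set $J = \cP \sqcup \cL \sqcup \{0\}$ and take an integer $m \geq n + 4$, which will be chosen large at the end.
Let $\Gr$ be the Grassmannian of rank $n$ quotients of $W^m$, with universal quotient $\cQ$, and set $M = \Gr^J$.
For $j \in J$, let $\cG_j$ be the pullback of $\cQ \otimes \cQ^{\vee}$ from the $j$-th factor.
It comes with the unit $\iota_j \colon \cO \to \cG_j$, which is the inclusion of a subbundle, and the trace $\tr_j \colon \cG_j \to \cO$, which is surjective.
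They satisfy
\begin{equation}\label{eq:trace}
    \tr_j \circ \, \iota_j = n .
\end{equation}
For $I \subset J$, set $\cG_I = \bigotimes_{j \in I} \cG_j$.
We claim that
\begin{equation}\label{eq:vanishing}
    \Ext^i_{M_k}(\cG_I, \cG_{I'}) = 0 \qquad (1 \leq i \leq 3).
\end{equation}
We also claim that, for every Artinian $B \in \cC$, the $B$-module $\Hom_{M_B}(\cG_I, \cG_{I'})$ is free, with the following \textit{standard basis}.
It consists of the tensor products over $j \in I \cup I'$ whose $j$-th factor is $\tr_j$ for $j \in I \setminus I'$, is $\iota_j$ for $j \in I' \setminus I$, and is either $\id$ or $\iota_j \tr_j$ for $j \in I \cap I'$.

To prove this, let $V = k^n$ and let $\Sigma \subset \Hom(k^m, V)$ be the open set of surjections, so that $\Gr_k = \Sigma/\GL_n$.
The complement of $\Sigma$ has codimension $m - n + 1 \geq 5$.
Hence $\rH^0(\Sigma, \cO)$ is the polynomial ring and $\rH^i(\Sigma, \cO) = 0$ for $1 \leq i \leq 3$.
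The centre of $\GL_n$ acts with non-zero weights on homogeneous polynomials of positive degree.
The spectral sequence of the torsor $\Sigma \to \Gr_k$ therefore gives
\[
\rH^i\big(\Gr_k, (\cQ \otimes \cQ^{\vee})^{\otimes e}\big) \cong \Ext^i_{\GL_n}(V^{\otimes e}, V^{\otimes e}) \qquad (i \leq 3).
\]
We need this for $e = 0, 1, 2$.
The modules $k$ and $V$ are both Weyl modules and dual Weyl modules.
The module $V^{\otimes 2}$ has a good filtration with factors $\Lambda^2 V$ and $S^2 V$, and dually a Weyl filtration with the same two highest weights.
By \cite[II.4.13]{Jan}, the group above vanishes for $i > 0$, and for $i = 0$ it has dimension $1, 1, 2$ respectively.
The maps listed above are linearly independent over $k$, so they form bases.
The K\"unneth formula proves both claims over $k$, and the statement over $B$ follows from the vanishing of $\Ext^1$.

\subsection*{The monad}

Consider the following vector bundles on $M$:
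\begin{gather*}
    C^{-1} = \bigoplus_{a \in \cP} \cG_a, \qquad C^1 = \bigoplus_{l \in \cL} \cG_l, \\
    C^0 = \cO^{3} \oplus \bigoplus_{(a, l) \notin \Gamma} (\cG_a \otimes \cG_l) \oplus (C^{-1} \otimes \cG_0) \oplus (C^1 \otimes \cG_0).
\end{gather*}
Here and below $(a,l)$ denotes an element of $\cP \times \cL$.
We describe a pair of maps $\phi \colon C^{-1} \to C^0$ and $\psi \colon C^0 \to C^1$ by its coefficients in the standard bases, and name some of them:
\begin{itemize}
    \item $u_a$ is the vector of coefficients of $\phi \colon \cG_a \to \cO^3$, and $\xi_l$ is the covector of coefficients of $\psi \colon \cO^3 \to \cG_l$.
    \item For $(a, l) \notin \Gamma$, we let $\alpha_{al}$ be the coefficient of $\id \otimes \iota_l \colon \cG_a \to \cG_a \otimes \cG_l$ in $\phi$, and $\beta_{al}$ the coefficient of $\tr_a \otimes \, \id \colon \cG_a \otimes \cG_l \to \cG_l$ in $\psi$.
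    \item For all $(a,l)$, we let $\gamma_{al}$ be the coefficient of $\psi \colon \cG_a \otimes \cG_0 \to \cG_l$.
\end{itemize}
The component $\cG_a \to \cG_l$ of $\psi \phi$ equals $F_{al} \cdot \iota_l \tr_a$, where $F_{al}$ is a bilinear form with integer coefficients.
By \eqref{eq:trace}, a summand $\cG_I$ of $C^0$ with $I \not\subset \{a, l\}$ contributes a multiple of $n$ to $F_{al}$.
So does a composite through $\cG_a \otimes \cG_l$ which involves one of the basis elements $\iota_a \tr_a$ or $\iota_l \tr_l$.
Therefore
\begin{equation}\label{eq:F}
    F_{al} =
    \begin{cases}
        \xi_l(u_a) + n h_{al} & \text{if } (a, l) \in \Gamma, \\
        \xi_l(u_a) + \beta_{al} \alpha_{al} + n h_{al} & \text{if } (a, l) \notin \Gamma,
    \end{cases}
\end{equation}
where $n h_{al}$ is the sum of all these contributions.

Define a pair $(\bar{\phi}, \bar{\psi})$ over $k$ as follows.
Put $u_a = \bar{u}_a$, $\xi_l = \bar{\xi}_l$, $\alpha_{al} = 1$ and $\beta_{al} = - \bar{\xi}_l(\bar{u}_a)$.
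Let the component $C^{-1} \to C^{-1} \otimes \cG_0$ be $\id \otimes \iota_0$, and let the component $C^1 \otimes \cG_0 \to C^1$ be $\id \otimes \tr_0$.
Set all other coefficients equal to zero.
Then $\bar{\phi}$ is the inclusion of a subbundle, $\bar{\psi}$ is surjective, and $\bar{\psi} \bar{\phi} = 0$ by \eqref{eq:F}.
So
\[
\cE = \ker \bar{\psi} / \operatorname{im} \bar{\phi}
\]
is a vector bundle on $M_k$. Its rank $\rho \geq 3$ does not depend on $m$.

Let $P''$ be the power series ring over $W$ carrying the universal lifts of all the coefficients of $(\bar{\phi}, \bar{\psi})$.
The lifts of this pair satisfying $\psi \phi = 0$ are pro-represented by $R = P''/(F_{al})$.
We claim that $R \sim A$.

Each monomial of $h_{al}$ vanishes at $(\bar{\phi}, \bar{\psi})$, so $h_{al}$ lies in the maximal ideal of $P''$.
The component $\cG_a \to \cG_{a'} \otimes \cG_0$ of $\bar{\phi}$ is $\id \otimes \iota_0$ for $a' = a$ and zero otherwise.
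Hence the matrix $(\partial h_{al}/\partial \gamma_{a'l'})$ is the identity modulo the maximal ideal.
Similarly, the matrix $(\partial F_{al}/\partial \beta_{a'l'})$, indexed by pairs outside $\Gamma$, reduces to the identity, and all $\partial F_{al}/\partial \gamma_{a'l'}$ reduce to zero.
We may therefore change coordinates in $P''$, replacing each $\gamma_{al}$ by $y_{al} = -h_{al}$ and each $\beta_{al}$ by $F_{al}$, and keeping the others.
In these coordinates, $R$ is a power series ring over the right-hand side of \eqref{eq:tube}.
This proves the claim.

\subsection*{Deformations of the bundle}

Let $\Def_{\cE}$ be the functor of deformations of $\cE$ to vector bundles on $M_B$.
Taking the cohomology of a monad defines a morphism $\Spf R \to \Def_{\cE}$. We show that it is smooth.

Set $\cK = \ker \bar{\psi}$, so that there are exact sequences
\begin{equation}\label{eq:display}
    0 \to \cK \to C^0 \to C^1 \to 0, \qquad 0 \to C^{-1} \to \cK \to \cE \to 0
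\end{equation}
on $M_k$.
By \eqref{eq:vanishing}, the first gives $\Ext^1(\cK, C^0) = \Ext^2(\cK, C^{-1}) = 0$, and then the second gives $\Ext^2(\cE, C^{-1}) = 0$.

Let $B' \to B$ be a small extension.
Let $(\phi, \psi)$ be a $B$-point of $\Spf R$, with associated bundles $\cK_B$ and $\cE_B$, and let $\cE'$ be a lift of $\cE_B$ to $M_{B'}$.
Since $\Ext^2(\cE, C^{-1}) = 0$, the class of the second sequence of \eqref{eq:display} over $B$ lifts to the class of an extension
\[
0 \to C^{-1}_{B'} \to \cK' \to \cE' \to 0 .
\]
Since $\Ext^1(\cK, C^0) = 0$, the map $\cK_B \to C^0_B$ lifts to a map $\cK' \to C^0_{B'}$, which is again the inclusion of a subbundle.
Its cokernel is a lift of $C^1_B$.
Since $\Ext^1(C^1, C^1) = 0$, this lift is isomorphic to $C^1_{B'}$ by an isomorphism which is the identity over $B$.
We have obtained a lift of $(\phi, \psi)$ with cohomology $\cE'$, as required.

\subsection*{The Fano variety}

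Let $\pi \colon X = \bP(\cE) \to M_k$ be the bundle of rank one quotients of $\cE$.
We first show that $\Def_{\cE} \to \Def_X$ is smooth.
On $\Gr_k$ there is an exact sequence
\[
0 \to \cQ \otimes \cQ^{\vee} \to \cQ^{\oplus m} \to T_{\Gr_k} \to 0 .
\]
We have $\rH^1(\cQ) = 0$ by Kempf's vanishing theorem \cite[II.4.5]{Jan}, and we saw above that $\rH^2(\cQ \otimes \cQ^{\vee})$, $\rH^1(\cO)$ and $\rH^2(\cO)$ vanish.
Thus
\[
\rH^1(X, \pi^* T_{M_k}) = \rH^1(M_k, T_{M_k}) = 0, \qquad \rH^2(X, \cO_X) = 0 .
\]
Let $B' \to B$ be a small extension, $\cE_B$ a deformation of $\cE$, and $X'$ a lift of $\bP(\cE_B)$ to $B'$.
By the first vanishing the projection lifts to $\pi' \colon X' \to M_{B'}$, and by the second $\cO(1)$ lifts to a line bundle $L'$ on $X'$.
The morphism $\pi'$ is flat by the fibrewise criterion.
By cohomology and base change, $\cE' = \pi'_* L'$ is a vector bundle lifting $\cE_B$.
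The induced morphism $X' \to \bP(\cE')$ of flat $B'$-schemes is an isomorphism over $B$, hence an isomorphism.
This proves the smoothness.
It follows that $\Spf R \to \Def_X$ is smooth, so $R_X \sim R \sim A$.

It remains to choose $m$ so that $X$ is Fano.
Let $H$ be the exterior tensor product of the line bundles $\det \cQ$ on the factors of $M_k$.
It is ample, and $\omega_{M_k}^{-1} = H^m$.
We claim that $\cE \otimes H$ is globally generated.
The monad comes from a complex of representations of $\GL_n^J$, via the torsor $\Sigma^J \to M_k$.
Since $V \otimes V^{\vee} \otimes \det V \cong V \otimes \Lambda^{n-1} V$, the bundle $C^0 \otimes H$ is associated with a polynomial representation.
So the subquotient $\cE \otimes H$ is also associated with a polynomial representation $E$; that is, the action on $E$ extends to the monoid $\End(V)^J$.
For $v \in E$ and $\tau \in \Hom(V, k^m)^J$, the map
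\[
\Sigma^J \to E, \qquad q \mapsto (q \tau) \cdot v
\]
is equivariant and defines a section of $\cE \otimes H$.
If $\tau$ is a right inverse of $q$, its value at $q$ is $v$. This proves the claim.

Set $L = \cO(1) \otimes \pi^* H$.
By the claim, $L$ and $\pi$ define a closed immersion of $X$ into the product of a projective space and $M_k$.
Each $\cG_I$ has trivial determinant, hence so does $\cE$.
Therefore
\[
\omega_X^{-1} \cong \cO(\rho) \otimes \pi^* H^m \cong L^{\rho} \otimes \pi^* H^{m - \rho},
\]
which is ample as soon as $m > \rho$.
Since $\rho$ does not depend on $m$, the proof of Proposition \ref{prop:realize} is complete. \qed

\section{Applications}

\subsection{Complete intersections and ramified liftings}

For complete intersections we obtain the deformation ring itself, and not only its flat part.

\begin{cor}\label{cor:ci}
    Let $S$ be a flat local complete intersection of finite type over $\bZ$ with $S_{\bQ}$ smooth, and let $s \in S$ be a closed point with residue field $k$.
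    Then there is a Fano variety $X$ over $k$ with $R_X \sim \widehat{\cO}_{S, s}$.
\end{cor}

\begin{proof}
    Near $s$, the scheme $S$ is cut out in an open subset of $\bA^d_{\bZ}$ by a regular sequence of polynomials $f_1, \ldots, f_r$.
    Its generic fibre is smooth of dimension $d - r$, so the Jacobian matrix has rank $r$ along it.
    Hence $\widehat{\cO}_{S, s}$ is generically transversal, and Proposition \ref{prop:realize} applies.
\end{proof}

\begin{cor}\label{cor:ramified}
    Let $K'/K$ be a finite totally ramified extension.
    There is a Fano variety $X$ over $k$ with the following property: for $B \in \cC$, the variety $X$ lifts to a smooth projective scheme over $B$ if and only if there is a $W$-algebra homomorphism $\cO_{K'} \to B$.
\end{cor}

\begin{proof}
    By Krasner's lemma, $\cO_{K'}$ is a completion of the ring of integers of a number field.
    Corollary \ref{cor:ci} gives $X$ with $R_X \sim \cO_{K'}$.
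    Every formal deformation of $X$ is algebraizable, since $\omega_X^{-1}$ is ample.
    So $X$ lifts to $B$ exactly when there is a morphism $R_X \to B$ in $\cC$.
    The existence of such a morphism is invariant under $\sim$.
\end{proof}

\begin{rmk}
    The flat part $R_X^{\fl}$ need not be a complete intersection.
    For example, condition (ii) of Theorem \ref{thm:main} holds for the completed local rings of any order in a product of number fields, since there $\widehat{\Omega}[1/p] = 0$.
\end{rmk}

\begin{rmk}
    Proposition \ref{prop:realize} does not assume flatness.
    At the opposite extreme, it applies to every arithmetic ring in which $p$ is nilpotent, since the condition of Definition \ref{defin:GT} is then automatic.
\end{rmk}

\subsection{Singularities which do not occur}

Condition (ii) of Theorem \ref{thm:main} restricts the canonical module.

\begin{cor}\label{cor:Gorenstein}
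    Let $A$ be an arithmetic ring with $A \sim R_X^{\fl}$ for a Fano variety $X$ over $k$.
    Assume that $A$ is normal and that $A/pA$ is a domain.
    Then the canonical module of $A$ is free.
    In particular, if $A$ is Cohen--Macaulay, then it is Gorenstein.
\end{cor}

\begin{proof}
    The generic fibre is smooth, so $\omega_A[1/p] \cong \det \widehat{\Omega}_A[1/p]$.
    This module is free, because $\widehat{\Omega}_A[1/p]$ is stably free.
    Since $p$ is a prime element, the map of divisor class groups $\operatorname{Cl}(A) \to \operatorname{Cl}(A[1/p])$ is injective.
    So the reflexive module $\omega_A$ is free.
\end{proof}

Here is an example with $k = \bF_p$.
Let $C$ be the coordinate ring over $\bZ$ of the scheme of $2 \times 3$ matrices $(x_{ij})$ of rank at most one, and set
\[
S = \Spec C/(x_{11} + x_{22} - p).
\]
The generic fibre of $S$ is the complement of a hyperplane section in $\bP^1 \times \bP^2$, so it is smooth.
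The ring $C$ is Cohen--Macaulay, and the fibre of $S$ at $p$ is the cone over a smooth cubic scroll, which is normal.
Let $A$ be the completed local ring of $S$ at the vertex of this cone.
Then $A$ is flat over $W$, normal and Cohen--Macaulay, and $A/pA$ is a domain.
It has Cohen--Macaulay type two, so it is not Gorenstein.
By Corollary \ref{cor:Gorenstein}, there is no Fano variety $X$ over $\bF_p$ with $R_X^{\fl} \sim A$, and hence none with $R_X \sim A$.

\appendix

\section{Reduction to incidence equations}

We need the scheme-theoretic form of von Staudt's constructions, which underlies Mn\"ev's theorem \cite{Mne, LV}.
We give the argument because we have to keep track of the number of equations.
Distinct indices are allowed to give the same point or line.

\begin{lem}\label{lem:incidence}
    Let $A$ be a generically transversal ring.
    There are finite sets $\cP$ and $\cL$, a subset $\Gamma \subset \cP \times \cL$, non-zero vectors $\bar{u}_a \in k^3$ for $a \in \cP$, and non-zero covectors $\bar{\xi}_l$ for $l \in \cL$, with $\bar{\xi}_l(\bar{u}_a) = 0$ for $(a, l) \in \Gamma$, such that the following holds.
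    Let $P'$ be the power series ring over $W$ carrying the universal lifts $u_a$ and $\xi_l$.
    Then the tuple $g = (\xi_l(u_a))_{(a, l) \in \Gamma}$ is generically transversal, and $P'/(g) \sim A$.
\end{lem}

\begin{proof}
    Write $A = P/(f_1, \ldots, f_r)$ as in Definition \ref{defin:GT}, where $P$ is the completed local ring of $\bA^d$ at $(s_1, \ldots, s_d) \in k^d$.
    We view the $u_a$ as points and the $\xi_l$ as lines in $\bP^2$, and build the configuration in steps.
    At each step we record the ring $D = P'/(g)$ and the number $v = 3|\cP| + 3|\cL| - |\Gamma|$.

    Start with the four points $[1:0:0]$, $[0:1:0]$, $[0:0:1]$, $[1:1:1]$ and no lines.
    Then $D$ is a power series ring in $v = 12$ variables.
    A unique element of $\mathrm{PGL}_3(D)$ moves the universal lifts to the standard frame, and we use it to fix affine coordinates on the plane.

    We use two operations.
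    The first adds a line, declared incident to two points which are distinct over $k$.
    The second adds a point, declared incident to two lines which are distinct over $k$.
    Each increases $v$ by one and replaces $D$ by $D[[t]]$, where $t$ accounts for the scaling of the new vector or covector.
    With them we construct the two axes, the line at infinity, the horizontal line through $(1,1)$, and the points $(1, 0)$ and $(0, 1)$.
    We can also draw the parallel to a given affine line through a given affine point, by first meeting the line at infinity.

    For each $i$, add a point which reduces to $(s_i, 0)$ and is declared incident only to the horizontal axis.
    This increases $v$ by two and adds two formal variables, one of which gives the coordinate $x_i$ of the point.

    Suppose that $(b, 0)$ and $(c, 0)$ have been constructed.
    The vertical line through $(c,0)$ gives the point $(c, 1)$.
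    The parallel through $(0, 1)$ to the line joining $(c, 1)$ and $(b, 0)$ meets the horizontal axis at $(b - c, 0)$.
    The parallel through $(c, 0)$ to the line joining $(1, 0)$ and $(0, 1)$ meets the vertical axis at $(0, c)$.
    The parallel through $(0, c)$ to the line joining $(0, 1)$ and $(b, 0)$ meets the horizontal axis at $(bc, 0)$.
    Each of these steps is allowed whatever the residues of $b$ and $c$ are.

    We can thus construct the points $(f_j(x), 0)$ for $1 \leq j \leq r$.
    Subtracting zero if necessary, we arrange that they have distinct indices and have not been declared incident to the vertical axis.
    At this stage $D \cong P[[t_1, \ldots, t_e]]$ and $v = d + e$ for some $e$.
    Now declare these $r$ points incident to the vertical axis.
    The $j$-th new equation is a unit times $f_j(x)$.
    So the final configuration has
    \[
    D \cong A[[t_1, \ldots, t_e]], \qquad v = d - r + e .
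    \]
    The $v$-th Fitting ideal of $\widehat{\Omega}_D$ is generated by the $(d - r)$-th Fitting ideal of $\widehat{\Omega}_A$, so it contains a power of $p$.
    Hence $g$ is generically transversal.
\end{proof}

\end{document}
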